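\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{\bf Graph manifolds as associative submanifolds\\ of a compact $G_2$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We exhibit a closed simply connected $7$-manifold in which every closed
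oriented graph manifold embeds as a rigid associative submanifold, for a
suitable metric with holonomy $G_2$. If immersions are allowed, one metric
serves for all graph manifolds at once. In particular all lens spaces, all
Seifert fibred spaces and all non-hyperbolic Thurston geometries occur. The
$7$-manifold is an extra-twisted connected sum, and the associatives are
assembled from copies of ten rational curves, using a gluing theorem whose
constants do not depend on the number of pieces.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the question of which closed $3$-manifolds occur as associative
submanifolds of compact manifolds with holonomy $G_2$, and we settle it for the
class of graph manifolds.

A torsion-free $G_2$-structure on a $7$-manifold $M$ is a definite $3$-form
$\phi$ which is parallel for the metric it induces. An immersion $N\to M$ of an
oriented $3$-manifold is \emph{associative} if $\phi$ pulls back to the volume
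form \cite{HL}. Its infinitesimal deformations are the kernel of a self-adjoint
Dirac operator on the normal bundle \cite{McL}. We call a closed associative
\emph{rigid} if this operator is invertible. It is then isolated, and it
survives small deformations of $\phi$.

The topology of associatives enters the proposals for counting them. Joyce
\cite{Joy2} weights a rational homology sphere $N$ by $|H_1(N,\Z)|$, while Doan
and Walpuski \cite{DW} use the Seiberg--Witten theory of $N$.

\subsection{Associatives in compact $G_2$-manifolds}

Locally the topology is unrestricted: by Robles and Salur \cite{RS}, every
closed oriented real analytic Riemannian $3$-manifold is associative in some,
generally incomplete, torsion-free $G_2$-manifold. When $M$ is compact with
holonomy $G_2$, the constructions in the literature give a short list of types.
The first examples are Joyce's fixed loci of involutions \cite[\S12.6]{Joy1}.
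Corti, Haskins, Nordstr\"om and Pacini \cite{CHNP} found rigid copies of
$S^1\times S^2$ in twisted connected sums, and Dwivedi, Platt and Walpuski
\cite{DPW} constructed associatives near the exceptional sets of generalised
Kummer constructions. Closest to this paper is the work of Bera \cite{Ber}. He
proved a gluing theorem for a pair of asymptotically cylindrical (ACyl)
associatives, parallel to the one of S\'a Earp and Walpuski for instantons
\cite{SW}, and obtained $S^3$, $\R\PP^3$ and $\R\PP^3\#\R\PP^3$.

In Calabi--Yau geometry, Lagrangian and special Lagrangian graph manifolds have
been built from tropical curves \cite{Mik,MR,CLL}.

\subsection{Realising graph manifolds}

A \emph{graph manifold} is a closed oriented $3$-manifold which can be cut along
tori into circle bundles over surfaces \cite{Wal}. The class contains all
Seifert fibred spaces, hence all spherical space forms, and all manifolds with
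Sol geometry. It is closed under connected sums.

\begin{thm}\label{thm:main}
There is a closed simply connected $7$-manifold $M$ with the following
properties.
\begin{enumerate}
\item Every graph manifold embeds in $M$ as a rigid associative submanifold, for
some torsion-free $G_2$-structure with holonomy $G_2$.
\item There is one torsion-free $G_2$-structure $\phi$ on $M$, with holonomy
$G_2$, for which every graph manifold admits a rigid associative immersion.
\end{enumerate}
\end{thm}

The construction controls volumes, which gives a counting statement.

\begin{cor}\label{cor:count}
There is $c>0$ such that, for all large $V$, at least $V^{cV}$ pairwise
non-homeomorphic closed connected $3$-manifolds admit rigid associative
immersions into $(M,\phi)$ of volume at most $V$.
\end{cor}

The $G_2$-structure in (i) depends on the graph manifold, and we do not claim
that the immersions in (ii) are embeddings. The method says nothing about
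$3$-manifolds with hyperbolic pieces.

\subsection{Survey of the proof of Theorem \ref{thm:main}}

\begin{itemize}
\item Section \ref{sec:M} constructs $M$ as one of Nordstr\"om's extra-twisted
connected sums \cite{Nor}, with gluing angle $\pi/4$. Its building blocks
$Z_\pm$ are blow-ups of Fano $3$-folds along curves $C_\pm$.

\item A holomorphic curve in $Z_\pm$ gives an ACyl associative with torus ends.
In Section \ref{sec:glue} we show that, under a linear condition on a finite
collection of curves, copies of these pieces can be glued along any graph, with
a neck length independent of the graph.

\item In Section \ref{sec:curves} we find ten curves satisfying the condition.
We use a device of Menet, Nordstr\"om and S\'a Earp \cite[Lemma 2.5]{MNS}: the
blow-up curve can be chosen after the matching, through prescribed points and
with tangents that give transversality.

\item In Section \ref{sec:top} we assemble every graph manifold from the ten
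pieces. The angle $\pi/4$ is what makes all gluing matrices available.

\item In Section \ref{sec:sep} we move $C_-$ so that the copies of the ten
curves become disjoint. Section \ref{sec:proof} concludes.
\end{itemize}

\section{An extra-twisted connected sum}\label{sec:M}

We first match two K3 surfaces at angle $\pi/4$, and then recall the
$G_2$-manifold which such a matching produces.

\subsection{Lines on an intersection of two quadrics}

Let $Y\subset\PP^5$ be a smooth intersection of two quadrics. A line
$\ell\subset Y$ has normal bundle of degree $0$ contained in $\cO(1)^4$. So
$\cN_{\ell/Y}$ is either trivial or $\cO(1)\oplus\cO(-1)$, and in the second
case we call $\ell$ \emph{special}. In both cases $H^1(\cN_{\ell/Y})=0$, so the
lines form a smooth surface. The following is classical.

\begin{lem}\label{lem:lines}
$Y$ contains no plane, and finitely many lines pass through each of its points.
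The special lines form a non-empty divisor in the surface of lines.
\end{lem}

\begin{proof}
By the Lefschetz theorem, surfaces in $Y$ have degree divisible by $4$.
Infinitely many lines through a point would sweep out a surface of degree at
most $2$ in the tangent $\PP^3$. This proves the first sentence. It follows that
each component of the surface of lines covers $Y$, so its general member has
trivial normal bundle. As $\chi(\cN_{\ell/Y}(-1))=0$, the special lines are cut
out locally by a determinant.

To find one, write $Y=\{\sum c_ix_i^2=\sum c_i\lambda_ix_i^2=0\}$ with distinct
$\lambda_0,\dots,\lambda_5$ and $c_i^{-1}=\prod_{j\ne i}(\lambda_i-\lambda_j)$.
Then $\sum c_i\lambda_i^k=0$ for $k\le4$. Hence the line spanned by the vectors
$(1)_i$ and $(\lambda_i)_i$ lies on $Y$, and the plane spanned by it and
$(\lambda_i^2)_i$ is tangent to $Y$ along it. Its normal bundle therefore
contains $\cO(1)$.
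\end{proof}

\subsection{The matching}

\begin{lem}\label{lem:match}
There is a hyper-K\"ahler K3 surface $S$ with two hyper-K\"ahler triples related
by
\begin{equation}\label{eq:rot}
\omega^K_-=-\omega^K_+,\qquad
\omega^I_-+i\omega^J_-=e^{i\pi/4}(\omega^I_+-i\omega^J_+),
\end{equation}
such that the complex surfaces $S_\pm:=(S,I_\pm)$ satisfy:
\begin{enumerate}
\item $S_-$ is a quartic in $\PP^3$, and $S_+=Y\cap\{Q=0\}$ for a smooth
intersection of two quadrics $Y\subset\PP^5$ and a quadratic form $Q$;
\item the hyperplane class $h_\pm$ generates $\mathrm{Pic}\,S_\pm$, and
$[\omega^I_\pm]$ is a positive multiple of it;
\item some special line of $Y$ is transverse to $S_+$.
\end{enumerate}
\end{lem}

\begin{proof}
Embed the even lattice with basis $h_+,h_-$ and Gram matrix
$\left(\begin{smallmatrix}8&4\\4&4\end{smallmatrix}\right)$ primitively in the
K3 lattice. The unit vectors $a_\pm=h_\pm/|h_\pm|$ make an angle $\pi/4$, so the
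equation $a_-+ib_-=e^{i\pi/4}(a_+-ib_+)$ defines unit vectors $b_\pm\perp a_\pm$
in their span. Let $c$ be a very general real vector of square $1$ orthogonal to
$h_+$ and $h_-$. The lattice vectors orthogonal to $b_\pm$ and $c$ are then the
multiples of $h_\pm$. In particular none except $0$ is orthogonal to
$a_+,b_+,c$. By surjectivity of the period map, these are the classes of a
hyper-K\"ahler triple. Define the second triple by \eqref{eq:rot}. Then (ii)
holds, and (i) follows from \cite{SD} and Bertini's theorem.

By Lemma \ref{lem:lines}, (iii) holds for a general pair $(Y,Q)$. So it holds,
for a suitable $Y$, on a dense Zariski open subset of the moduli space of K3
surfaces of degree $8$. As $c$ varies, the period $b_++ic$ sweeps out a totally
real submanifold of half dimension in the period domain. No open piece of it
lies in a proper analytic subset, so we can arrange (iii).
\end{proof}

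\subsection{The $G_2$-manifold}

Let $X\subset\PP^6$ be the double cover $x_6^2=Q$ of $Y$, with covering
involution $\tau$. It is a Fano $3$-fold, and the fixed locus $S_+$ of $\tau$ is
anticanonical. For smooth curves $C_+\in|\cO_{S_+}(1)|$ and
$C_-\in|\cO_{S_-}(4)|$ put
\[
Z_+:=\mathrm{Bl}_{C_+}X,\qquad Z_-:=\mathrm{Bl}_{C_-}\PP^3 .
\]
The proper transform of $S_\pm$, which we identify with $S$, is anticanonical
with trivial normal bundle, and $\tau$ lifts to $Z_+$. We fix $C_+$ once and for
all, disjoint from the line of Lemma \ref{lem:match}(iii). The curve $C_-$ will
be chosen later.

By \cite[Theorem D]{HHN}, $V_\pm:=Z_\pm\setminus S$ has an ACyl Calabi--Yau
structure, with end modelled on $\R_+\times S^1\times S$ and the triples
\eqref{eq:rot}. On $V_+$ we take it $\tau$-invariant. Write $t_\pm,\psi_\pm$ for
the coordinates on $\R_+\times S^1$, and set
\[
M_+:=(S^1\times V_+)/\Z_2,\qquad M_-:=S^1\times V_-,\qquad
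\phi_\pm:=d\theta_\pm\wedge\omega_\pm+\mathrm{Re}\,\Omega_\pm .
\]
Here $\Z_2$ acts by $\tau$ and by half a turn of the new circle, whose
coordinate is $\theta_\pm$. Both circles have length $\sqrt2$ on the positive
side and $1$ on the negative side. The formula
$\theta_-+i\psi_-=e^{i\pi/4}(\theta_+-i\psi_+)$ identifies both cross-sections
with one product $\TT^2\times S$. Truncate $M_\pm$ at $t_\pm=T+1$ and glue by
$t_-=2T-t_+$ to obtain a closed manifold $M$.

\begin{thm}[{\cite[\S1]{Nor}, \cite[Theorem 5.34]{Kov}}]\label{thm:etcs}
The manifold $M$ is simply connected. There is $\delta>0$ such that, for all
large $T$, it carries a torsion-free $G_2$-structure $\phi_T$ with holonomy
$G_2$ and $\|\phi_T-\phi_\pm\|_{C^k}=O(e^{-\delta T})$ on the truncation of
$M_\pm$, for every $k$.
\end{thm}

For the bounds on higher derivatives see also \cite{Lan}. The smooth curves
$C_-$ form a connected family, so the diffeomorphism type of $M$ does not depend
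on $C_-$.

Let $e_1,e_2\in H_1(\TT^2,\Z)$ be the basis given by the $\theta_-$-circle and
the $\psi_-$-circle. Then
\begin{equation}\label{eq:circles}
[\theta_+\text{-circle}]=e_1+e_2,\qquad[\psi_+\text{-circle}]=e_1-e_2 .
\end{equation}

\section{Gluing arbitrarily many pieces}\label{sec:glue}

For a fixed set of pieces, the gluing below is of the kind carried out in
\cite{Ber}. We give a full argument because we need constants that are
independent of the number of pieces.

\subsection{Associatives from curves}

Call a smooth rational curve $\Gamma\subset Z_\pm$ \emph{admissible} if it meets
$S$ transversely in a non-empty set $\partial\Gamma$ and, in the case of $Z_+$,
is $\tau$-invariant. It is \emph{positive} or \emph{negative} according to the
block containing it. The points of $\partial\Gamma$ are its \emph{ends}, and a
curve with two ends is an \emph{annulus}.

The image $\widehat\Gamma$ of $S^1\times(\Gamma\setminus S)$ in $M_\pm$ is an
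embedded associative. Near $p\in\partial\Gamma$ the curve is a graph over the
normal direction to $S$. So the corresponding end of $\widehat\Gamma$ is the
graph of a map $[t_0,\infty)\times\TT^2\to S$ which converges exponentially,
with all derivatives, to the constant $p$.

Let $\cJ_\Gamma$ be $H^0(\cN_{\Gamma/Z_-})$ if $\Gamma$ is negative, and the
$\tau$-invariant part of $H^0(\cN_{\Gamma/Z_+})$ if it is positive. By
transversality, $u\in\cJ_\Gamma$ has a value $u(p)\in T_pS$ at each end.

\begin{lem}\label{lem:kernel}
The space of bounded infinitesimal deformations of $\widehat\Gamma$ is
$\cJ_\Gamma$, and $u\in\cJ_\Gamma$ converges to $u(p)$ along the end at $p$.
\end{lem}

\begin{proof}
On $S^1\times(\Gamma\setminus S)$ the Dirac operator is
$I\partial_\theta+D_\Gamma$. Here $D_\Gamma$ is a formally self-adjoint Dirac
operator on $\Gamma\setminus S$ which anticommutes with $I$, and its kernel
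consists of the holomorphic normal fields (see \cite[\S5]{CHNP}). A Fourier
coefficient $f$ of a bounded solution, with frequency $k$ in $\theta$, therefore
satisfies $D_\Gamma^2f=-k^2f$. Integration by parts gives
$k^2\int\chi^2|f|^2\le\int|d\chi|^2|f|^2$ for compactly supported $\chi$. The
ends are cylindrical, so we can let $\chi\to1$ with $\int|d\chi|^2\to0$. Hence
$f=0$ unless $k=0$.

Thus bounded solutions are bounded holomorphic normal fields on
$\Gamma\setminus S$. The ACyl metric is uniformly equivalent to a Hermitian
metric on $T_{Z_\pm}(-\log S)$, and the quotient of
$T_{Z_\pm}(-\log S)|_\Gamma$ by $T_\Gamma(-\log\partial\Gamma)$ is
$\cN_{\Gamma/Z_\pm}$. So these fields are those which extend holomorphically
over $\partial\Gamma$, and their limits are their values there. On the positive
side, the fields which descend to $\widehat\Gamma$ are the invariant ones.
\end{proof}

\subsection{Hyperbolic collections and patterns}

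Let $\cC$ be a finite collection of admissible curves, and call their ends
\emph{marked points}. Suppose that a real $2$-plane $L_p\subset T_pS$ is given
at each marked point. For $u\in\cJ_\Gamma$ write
\[
u(p)=\xi_p(u)+\eta_p(u)\in L_p\oplus L_p^\perp,
\]
and let $|\xi(u)|$, $|\eta(u)|$, $\|u\|$ be the maxima of $|\xi_p(u)|$,
$|\eta_p(u)|$, $|u(p)|$ over $p\in\partial\Gamma$. The next condition is
modelled on the cone criterion of hyperbolic dynamics.

\begin{defi}\label{def:hyp}
The collection $\cC$ is \emph{hyperbolic} if $\|\cdot\|$ is a norm on each
$\cJ_\Gamma$, and there are $\eps,K\ge0$ with $\eps K<1$ such that
\[
|\eta(u)|\le\eps|\xi(u)|\ \text{ on positive curves},\qquad
|\xi(u)|\le K|\eta(u)|\ \text{ on negative curves}.
\]
\end{defi}

\begin{defi}
A \emph{pattern} is a graph $G$ whose vertices $v$ are labelled by curves
$\Gamma_v\in\cC$ and whose edges are labelled by marked points. Each edge must
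join a positive vertex to a negative one, and the labels must give a bijection
between the edges at $v$ and $\partial\Gamma_v$.
\end{defi}

A finite pattern defines a closed oriented $3$-manifold $N_G$: take a truncated
copy of $\widehat\Gamma_v$ for each vertex, and glue by the identity of $\TT^2$
along each edge.

\begin{lem}\label{lem:linear}
Let $G$ be a pattern, possibly infinite, on a hyperbolic collection. Suppose that
the fields $u_v\in\cJ_{\Gamma_v}$ are uniformly bounded, and that
$u_v(p)=u_{v'}(p)$ for each edge $vv'$ with label $p$. Then all $u_v$ vanish.
\end{lem}

\begin{proof}
Let $a$ and $b$ be the suprema of $|\xi_p|$ and $|\eta_p|$ over the edges. Every
edge has a vertex of each sign, so $b\le\eps a$ and $a\le Kb$. Hence $a=b=0$.
\end{proof}

\subsection{The gluing theorem}

\begin{thm}\label{thm:glue}
Let $\cC$ be hyperbolic. There are $T_0$ and $C$ such that, for all $T\ge T_0$
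and every finite pattern $G$, there is a rigid associative immersion
$N_G\to(M,\phi_T)$ of volume at most $CT$ times the number of vertices of $G$.
It is an embedding if $\Gamma_v\cap\Gamma_{v'}=\emptyset$ for all distinct
vertices $v,v'$ of the same sign.
\end{thm}

\begin{proof}
\emph{Step 1: the equation.} On each end of each $\widehat\Gamma$, cut off the
graphing map so that it is constant for $t\ge T-1$. The pieces then fit together
to an immersion $\iota\colon N_G\to M$. It has finitely many local models, so
its geometry is bounded uniformly in $T$ and $G$. All constants below are
independent of both, and $\delta$ is decreased if necessary.

The associator of $\phi_T$ is a vector-valued $3$-form. Its value on a $3$-plane
is orthogonal to that plane, and vanishes exactly when the plane is associative
for one of its orientations \cite{HL}. Given a normal field $u$, evaluate the
associator along $\exp_\iota u$, transport it back to $\iota$, and let $F(u)$ be
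the normal part. For $C^1$-small $u$, the immersion $\exp_\iota u$ is
associative if and only if $F(u)=0$. Write $F(u)=F(0)+Du+R(u)$ with $D=dF_0$,
and let $\|\cdot\|_j$ be the $C^{j,1/2}$ norm. By Theorem \ref{thm:etcs} and
bounded geometry, for small $u,u'$,
\begin{equation}\label{eq:nonlinear}
\|F(0)\|_0\le Ce^{-\delta T},\qquad
\|R(u)-R(u')\|_0\le C(\|u\|_1+\|u'\|_1)\|u-u'\|_1 .
\end{equation}

On each piece, $D$ differs from the Dirac operator of $\widehat\Gamma_v$ by
$O(e^{-\delta T})$. On the neck $[t_0,2T-t_0]\times\TT^2$ of an edge with label
$p$, identify the normal spaces with $T_pS$. There $D$ differs by
$O(e^{-\delta\min(t,2T-t)})$ from the flat operator
\[
D_\infty=J_1\partial_t+J_2\partial_\theta+J_3\partial_\psi,
\]
where the $J_i$ are anticommuting complex structures on $T_pS$. Let $\bar u(t)$
be the mean of $u$ over $\{t\}\times\TT^2$. Averaging and integrating in $t$
gives
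\begin{equation}\label{eq:mean}
|\bar u(t)-\bar u(t')|\le CT\|Du\|_0+Ce^{-\delta t_1}\|u\|_1
\qquad\text{for }t,t'\in[t_1,2T-t_1],\ t_1\ge t_0 .
\end{equation}

\emph{Step 2: the linear estimate.} We claim that, for large $T$ and all $G$,
\begin{equation}\label{eq:estimate}
\|u\|_1\le CT\|Du\|_0 .
\end{equation}
Otherwise there are $T_n\to\infty$, patterns $G_n$ and fields $u_n$ with
$\|u_n\|_1=1$ and $T_n\|Du_n\|_0\to0$. By the Schauder estimate,
$|u_n(q_n)|\ge c>0$ at some point $q_n$, lying in the piece of a vertex $v_n$.

Pass to the universal covering tree of the component of $G_n$ containing $v_n$,
rooted at $v_n$, and lift $u_n$. There are finitely many labelled rooted balls
of each radius. So along a subsequence these trees converge to a pattern
$G_\infty$, and on the piece of each vertex $v$ of $G_\infty$ the $u_n$ converge
in $C^1_{\mathrm{loc}}$. By Lemma \ref{lem:kernel} the limits are uniformly
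bounded elements $u_v\in\cJ_{\Gamma_v}$. Apply \eqref{eq:mean} with $t=t_1$ and
$t'=2T_n-t_1$, let $n\to\infty$, and then let $t_1\to\infty$. This shows that
the $u_v$ agree across the edges. By Lemma \ref{lem:linear} they vanish.

Consequently $q_n$ tends to infinity along an end of the root piece. Since
$\bar u_n(t_1)\to0$ for each fixed $t_1$, inequality \eqref{eq:mean} gives
$\bar u_n(t(q_n))\to0$. After recentring at $q_n$, a subsequence converges to a
bounded solution of $D_\infty u=0$ on $\R\times\TT^2$. It is harmonic, hence
constant, and its mean is zero. This contradicts $|u_n(q_n)|\ge c$.

\emph{Step 3: conclusion.} An elliptic differential operator on a closed
$3$-manifold has index zero, so $D$ is invertible by \eqref{eq:estimate}. By
\eqref{eq:nonlinear}, for $T$ large the map $u\mapsto-D^{-1}(F(0)+R(u))$ is a
contraction of a ball of radius $O(Te^{-\delta T})$. Its fixed point is smooth
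by elliptic regularity and gives the associative immersion, with the stated
volume bound. The operator $dF_u$ differs from $D$ by $O(Te^{-\delta T})$, so it
is invertible too, which is rigidity. Under the disjointness hypothesis,
distinct edges have distinct labels, and $\iota$ is an embedding with a tubular
neighbourhood of radius independent of $T$. Then $\exp_\iota u$ is also an
embedding.
\end{proof}

\section{A hyperbolic collection of ten curves}\label{sec:curves}

We take positive curves for which Definition \ref{def:hyp} holds with $\eps=0$.
We then draw curves in $\PP^3$ through their ends, and choose $C_-$ last.

\subsection{Curves in $Z_+$}

Let $\ell\subset Y$ be a line meeting $S_+$ transversely at two points
$p,q\notin C_+$. Its preimage in $Z_+$ is an admissible annulus $\Gamma$. The
normal bundle of $\Gamma$ is pulled back from $\ell$, so
$\cJ_\Gamma=H^0(\cN_{\ell/Y})$. If $\ell$ is special, let $L_p$ and $L_q$ be the
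fibres of $\cO(1)\subset\cN_{\ell/Y}$. Evaluation is then an isomorphism
$\cJ_\Gamma\to L_p\oplus L_q$.

The exceptional fibre $E$ over a point $o\in C_+$ is also admissible, with the
single end $o$. Such fibres were used in \cite{MNS,Ber}. Its normal bundle is
$\cO\oplus\cO(-1)$, and evaluation is an isomorphism from $\cJ_E$ to
$L_o:=T_oC_+$.

We take three special lines near the one in Lemma \ref{lem:match}(iii), and one
exceptional fibre. This gives positive curves $\alpha,\beta,\gamma,E$ with
\[
\partial\alpha=\{x,y\},\qquad\partial\beta=\{z,z'\},\qquad
\partial\gamma=\{w,w'\},\qquad\partial E=\{o\}.
\]
Call the two ends of $\alpha$, $\beta$ or $\gamma$ \emph{partners}. We now regard
the seven marked points as points of $S_-\subset\PP^3$, and write $[pq]$ for the
line through $p$ and $q$.

\begin{lem}\label{lem:position}
The curves $\alpha,\beta,\gamma,E$ can be chosen pairwise disjoint and such that:
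\begin{enumerate}
\item no three marked points are collinear, and no four are coplanar unless they
form two pairs of partners;
\item the lines $[xw],[yw],[z'w'],[yz],[zo]$ are transverse to $S_-$, and the
plane $\Pi$ through $x,y,z$ is not tangent to $S_-$ at $x$, $y$ or $z$;
\item the unmarked points of $S_-$ on $[z'w']$ and $[zo]$ lie neither on $\Pi$
nor on the plane $\Pi'$ through $x,y,w$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:lines}, each of the four curves moves in a complex
one-parameter family along which each of its ends moves. A family of pairwise
incident lines is concurrent or coplanar, so the same lemma lets us make the
curves disjoint.

Each marked point traces an $I_+$-holomorphic curve in $S$. No real $2$-plane is
invariant under both $I_+$ and $I_-$, as these generate the quaternions. So an
arbitrarily small motion takes any marked point off any given algebraic curve
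of $S_-$, while all other marked points except its partner stay fixed.

All the conditions are open, and we impose them one at a time. In (i), each
triple or quadruple in question contains a point whose partner is absent, and we
move that point. In (ii), none of the five lines joins partners, and a general
line through a point of $S_-$ is transverse to $S_-$. For the condition on
$\Pi$, move $z$ off the tangent planes at $x$ and $y$, and off the curve of
points whose tangent plane contains $x$. In (iii), move $o$ to handle $[zo]$.
For $[z'w']$, move $w'$ to handle $\Pi$ and move $z'$ to handle $\Pi'$.
\end{proof}

\subsection{Curves in $Z_-$}

Let $P\subset\Pi$ be a general conic through $x,y,z$. The curve $\Pi\cap S_-$ is
integral by Lemma \ref{lem:match}(ii), and smooth at $x,y,z$. By Bertini's
theorem, $P$ is smooth and transverse to $S_-$. It also misses $[z'w']$, which
meets $\Pi$ in a single point different from $x,y,z$. By Lemma
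\ref{lem:position}(i), the six curves
\begin{equation}\label{eq:six}
P,\quad[xw],\quad[yw],\quad[z'w'],\quad[yz],\quad[zo]
\end{equation}
meet each other only at marked points, with distinct tangents. Let $W$ be the
set of unmarked points in which they meet $S_-$. It has fifteen points, five on
$P$ and two on each line.

\begin{lem}\label{lem:W}
The set $W$ imposes independent conditions on cubics.
\end{lem}

\begin{proof}
Let $\pi,\pi'$ be equations of $\Pi,\Pi'$. We interpolate by
$f_3+\pi f_2+\pi\pi'f_1$, with $\deg f_j=j$. The set $W\cap\Pi$ consists of two
points on $[yz]$ and five points on $P$ off that line. The five impose
independent conditions on conics, so $f_3$ can take any values on $W\cap\Pi$.
The four points on $[xw]\cup[yw]$ lie in $\Pi'\setminus\Pi$ and are not
collinear, so $f_2$ can take any values there. The last four points lie on two
skew lines, off $\Pi\cup\Pi'$, and $f_1$ can take any values there.
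\end{proof}

\begin{prop}\label{prop:ten}
There is a smooth curve $C_-\in|\cO_{S_-}(4)|$, containing $W$ and no marked
point, such that the proper transforms $\Gamma\subset Z_-$ of the curves
\eqref{eq:six} are admissible and satisfy:
\begin{enumerate}
\item no non-zero $u\in\cJ_\Gamma$ has $u(p)\in L_p$ at every end;
\item the five lines have normal bundle $\cO\oplus\cO$;
\item $P$ has normal bundle $\cO(1)\oplus\cO$, and at each end $p$ the fibre of
$\cO(1)$ meets $L_p$ trivially.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:W} the ideal sheaf $\mathcal I_W$ is $4$-regular, so
$\mathcal I_W(4)$ is globally generated. A general quartic $g$ through $W$
therefore cuts out a smooth curve $C_-$ missing the marked points.

Let $\Gamma_0$ be one of the curves \eqref{eq:six}, with $n$ marked points and
$W\cap\Gamma_0=\{a_1,\dots,a_m\}$. Its proper transform $\Gamma$ meets $S$
exactly at its marked points. The sheaf $\cN_{\Gamma/Z_-}$ consists of the
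sections of $\cN:=\cN_{\Gamma_0/\PP^3}$ whose value at each $a_i$ lies in the
line
\[
T_{a_i}C_-\subset T_{a_i}S_-=\cN_{a_i}.
\]
So our conditions on $\Gamma$ depend only on the point of $(\PP^1)^m$ given by
these tangents. The rational map from $g$ to this point is dominant. Indeed, let
$\pi$ define a plane containing $\Gamma_0$, and let $f_i$ be a cubic vanishing
on all of $W$ except $a_i$. Adding a multiple of $\pi f_i$ to a general $g$
turns the tangent at $a_i$ and fixes those at the other $a_j$.

Each condition holds on a set which is open in $(\PP^1)^m$ for the real Zariski
topology. If that set is non-empty, the condition holds for an open dense set of
$g$. It therefore suffices to satisfy each condition by one choice of tangents.

For a line, $\cN=\cO(1)^2$ and $(n,m)=(2,2)$. For the conic,
$\cN=\cO(2)\oplus\cO(4)$ and $(n,m)=(3,5)$. In either case take a general
subbundle $\Lambda\cong\cO(n-1)$ of $\cN$, so that $\cN/\Lambda\cong\cO(m-1)$.
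At most a circle of complex lines meets a given real $2$-plane, so
$\Lambda_p\cap L_p=0$ at every end.

For (i), choose the tangents $\Lambda_{a_i}$. The image of $u\in\cJ_\Gamma$ in
$\cN/\Lambda$ then has $m$ zeros, so $u$ is a section of $\Lambda$. If
$u(p)\in L_p$ at every end, it has $n$ zeros and vanishes. For (ii), choose
tangents lying in the two different summands of $\cO(1)^2$. For (iii), choose
$\Lambda_{a_i}$ for $i\le4$ and another line at $a_5$. Then $\cN_{\Gamma/Z_-}$
is an extension of $\cO$ by $\Lambda(-a_5)\cong\cO(1)$.
\end{proof}

We keep the names \eqref{eq:six} for the proper transforms, and let $\cC$
consist of these six curves and $\alpha,\beta,\gamma,E$. Proposition
\ref{prop:ten}(i) gives:

\begin{cor}\label{cor:hyp}
The collection $\cC$ is hyperbolic, with $\eps=0$.
\end{cor}

\noindent NB.: Each marked point is an end of exactly one positive curve of
$\cC$. The choices in building a pattern are all on the negative side.

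\section{Assembling graph manifolds}\label{sec:top}

We show that the manifolds $N_G$ include all graph manifolds. We then prepare
the patterns for Section \ref{sec:sep}.

\subsection{Caps, forks and links}

Let $\Sigma$ be the pair of pants. After truncation, $\widehat P$ is
$\Sigma\times S^1$ with fibre $e_1$. By \eqref{eq:circles}, $\widehat E$ is a
solid torus with meridian $e_1-e_2$. An annulus gives $[0,1]\times\TT^2$.
Passing from one of its ends to the other induces an automorphism of
$H_1(\TT^2,\Z)$, its \emph{transport}, which fixes the $\theta_\pm$-circle and
reverses the $\psi_\pm$-circle. So negative and positive annuli have transports
\[
r=\begin{pmatrix}1&0\\0&-1\end{pmatrix}\qquad\text{and}\qquad
s=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]

Let $U$ be the string of annuli $\gamma,[z'w'],\beta$, which leads from $w$ to
$z$ and has transport $srs=-r$. For $p\in\{x,y\}$ we form the following
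fragments of patterns. Their free ends all belong to negative vertices.
\begin{itemize}
\item The \emph{cap} $K_p$ is the string $[pw],U,[zo],E$. It is a solid torus
with free end $p$.
\item The \emph{fork} $F_p$ is the string $[pw],U,P$, with $P$ attached at $z$.
It is $\Sigma\times S^1$, with free ends $p,x,y$.
\item The \emph{link} $A$ is the string $[xw],U,[yz]$. It is $[0,1]\times\TT^2$,
with free ends $x,y$ and transport $-r$.
\item The \emph{link} $B$ is obtained from $F_x$ by joining the free end of
$[xw]$ to a cap $K_y$, through one copy of $\alpha$. Its free ends are the ends
$x,y$ of $P$.
\end{itemize}
Both $r$ and $s$ preserve the set $\{\pm e_1\pm e_2\}$. So in $B$ the end $z$ of
$\widehat P$ is filled along a slope $e_2\pm e_1$, which meets the fibre once.
Hence $B$ is $[0,1]\times\TT^2$. The three boundary circles of $\Sigma$ have
class $e_2$ and sum to zero in $\widehat P$, so the transport of $B$ is
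\[
r'=\begin{pmatrix}1&\pm1\\0&-1\end{pmatrix}.
\]

A \emph{connection} is a string $\alpha,X_1,\alpha,\dots,X_k,\alpha$ with
$k\ge0$ and $X_i\in\{A,B\}$. It joins any free end $y$ to any free end $x$, and
it is again $[0,1]\times\TT^2$.

\begin{lem}\label{lem:matrices}
Every integer matrix of determinant $-1$ is the transport of a connection.
Inserting four consecutive links $A$, or six consecutive links $B$, does not
change the transport.
\end{lem}

\begin{proof}
The transports are the products $g_k\cdots g_1s$ with each $g_i$ equal to
$a=-sr$ or $b=sr'$. The matrix $a$ is a quarter turn, $b$ has determinant $1$
and trace $\pm1$, and $ab=rr'$ is an elementary matrix. So $a^4=b^6=1$, and
$a,b$ generate $\mathrm{SL}_2(\Z)$ as a monoid.
\end{proof}

\begin{prop}\label{prop:top}
Every graph manifold $N$ is orientation-preservingly diffeomorphic to $N_G$ for
a finite pattern $G$ on $\cC$.
\end{prop}

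\begin{proof}
Cut $N$ along tori into solid tori and copies of $\Sigma\times S^1$. This is
possible because a compact surface can be cut into discs, pairs of pants and
M\"obius bands, and the orientable circle bundle over the M\"obius band is also
Seifert fibred over a disc with two singular fibres.

Orient the dual graph so that no trivalent vertex is a source or a sink. To do
so, join an extra vertex to all the others and follow an Euler circuit. Label
the start of each edge by $y$ and its finish by $x$. Any permutation of the
boundary tori of $\Sigma\times S^1$ is induced by an orientation-preserving
diffeomorphism. So each piece can be identified with a cap or a fork, respecting
orientations and labels.

All free ends are negative, so they induce the same boundary orientation on
$\TT^2$. The gluing maps of $N$ thus have determinant $-1$, and Lemma
\ref{lem:matrices} realises them by connections.
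\end{proof}

\begin{rmk}
In an ordinary twisted connected sum, the circles of both sides are $e_1$ and
$e_2$. An exceptional fibre attached to $\widehat P$ would then kill the fibre,
and there would be no link $B$.
\end{rmk}

\subsection{Well-spaced patterns}

Delete from a pattern its vertices labelled $P$. We call the remaining components
\emph{chains}. They are paths of annuli, possibly terminating in $E$. For a
$P$-vertex $v$ and $p\in\{x,y,z\}$, the \emph{$p$-walk} from $v$ is the sequence
of vertices met on leaving $v$ through $p$, up to and including the first one
labelled $P$ or $E$.

\begin{lem}\label{lem:spaced}
Given an integer $\kappa\ge1$, the pattern in Proposition \ref{prop:top} can be
chosen so that:
\begin{enumerate}
\item its chains have pairwise different lengths;
\item for any two $P$-vertices there are $p\in\{x,y,z\}$ and $d\ge1$ such that
the labels on their $p$-walks first differ at step $d$, while for both $q\ne p$
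the first $\kappa d$ steps of their $q$-walks are annuli with equal labels.
\end{enumerate}
\end{lem}

\begin{proof}
Insert six links $B$ in each connection used in the proof of Proposition
\ref{prop:top}. Each $P$-vertex now belongs either to a link $B$ or to one of
the original forks. No chain joins a $P$-vertex to itself, or joins two original
forks. The $z$-walk from the $P$-vertex of a link $B$ ends in $E$; call that
chain a \emph{tail}.

Every walk begins with $\alpha$, or with $\beta,[z'w'],\gamma,[pw],\alpha$ for
some $p\in\{x,y\}$. After this first $\alpha$ we may insert a run of $4n$ links
$A$, for any $n$, without changing $N_G$. Order the chains with the tails first,
and lengthen them in this order, inserting a run at each end attached to a
$P$-vertex. Make each run longer than $\kappa(l+4)$, where $l$ is the greatest
length of the chains already treated. Then (i) holds.

Let $v\ne v'$ be $P$-vertices. If their $z$-walks differ at the fourth step, take
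$p=z$ and $d=4$. Otherwise, for each $q$, their $q$-walks agree at least to the
end of the shorter initial run. Consider the earliest chain attached to one of
the six ends of $v$ and $v'$. It is attached to only one of them: either it is a
tail, or $v$ and $v'$ are both original forks. Let $p$ be the label of that end
and $l$ the length of the chain. The other five ends carry runs longer than
$\kappa(l+4)$. So the $p$-walks first differ at some step $d\le l+1$, and (ii)
follows.
\end{proof}

\section{Separating the pieces}\label{sec:sep}

A pattern uses each curve many times, and different negative curves share ends.
We now remove these coincidences by a small deformation of $C_-$. This leaves the
matching of Lemma \ref{lem:match} untouched.

\begin{prop}\label{prop:sep}
For every graph manifold $N$ there are a smooth curve $C_-$, a hyperbolic
collection, and a finite pattern $G$ on it, such that $N_G\cong N$ and distinct
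vertices of the same sign carry disjoint curves.
\end{prop}

The proof occupies the rest of this section.

\subsection{Perturbing the collection}

For each negative $\Gamma\in\cC$ and each end $p$ of it, choose
$b_{\Gamma,p}\in L_p$ with $|b_{\Gamma,p}|<1$. The plane $L_p$ is $I_+$-complex,
so it is not an $I_-$-complex line. A general choice therefore satisfies, for
some $c>0$,
\begin{equation}\label{eq:offset}
\mathrm{dist}\bigl(b_{\Gamma,p}-b_{\Gamma',p},\;
T_pS\cap(T_p\Gamma+T_p\Gamma')\bigr)>2c
\end{equation}
whenever $\Gamma\ne\Gamma'$ are negative curves through $p$.

A section of $\cO(1)\oplus\cO$ with a zero lies in $\cO(1)$. So by Proposition
\ref{prop:ten}(iii), a non-zero $u\in\cJ_P$ with $u(q)\in L_q$ at two ends has
no zeros. By compactness there is $\rho>0$ such that
\begin{equation}\label{eq:nozero}
0\ne u\in\cJ_P,\quad|\eta_q(u)|\le\rho\|u\|\text{ at two ends }q
\quad\Longrightarrow\quad u\text{ has no zeros}.
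\end{equation}

Now replace the three special lines by nearby non-special lines. The marked
points move slightly, and we move the planes $L_p$, the vectors $b_{\Gamma,p}$
and the curves \eqref{eq:six} continuously with them. By Lemma \ref{lem:W}, we
can move $C_-$ so that it still contains $W$. The normal bundles of the lines in
$Y$ and of the negative curves have $H^1=0$, so the spaces $\cJ_\Gamma$ vary
continuously.

We obtain a new collection, still called $\cC$, with the same patterns. It is
hyperbolic with $K$ fixed and $\eps$ as small as we wish, and
\eqref{eq:offset} and \eqref{eq:nozero} still hold. We fix it so that
\[
\eps K\le\tfrac14,\qquad\eps\le\rho,\qquad4\eps(K+1)\le c .
\]
The gain is that every annulus now has trivial normal bundle. So on an annulus,
as on $E$, a non-zero element of $\cJ_\Gamma$ has no zeros. In particular there
is $\mu\ge1$ with
\begin{equation}\label{eq:mu}
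|u(p)|\le\mu|u(p')|\qquad
\text{for every annulus $\Gamma$, all $u\in\cJ_\Gamma$ and all }
p,p'\in\partial\Gamma .
\end{equation}
Choose an even integer $\kappa\ge2$ such that
\begin{equation}\label{eq:kappa}
4^{2-\kappa d/2}\le c\mu^{-d}\qquad\text{for all }d\ge1,
\end{equation}
and let $G$ be the pattern which Lemma \ref{lem:spaced} provides for $N$ and
$\kappa$.

\subsection{Moving the blow-up curve}

For each negative $\Gamma$, choose a section $\sigma_\Gamma$ of the normal bundle
of its image $\Gamma_0\subset\PP^3$ with $\sigma_\Gamma(p)=b_{\Gamma,p}$ at each
end. This is possible because that bundle is $\cO(1)^2$ or
$\cO(2)\oplus\cO(4)$. Let $g$ be a quartic defining $C_-$. By Lemma \ref{lem:W}
there is a quartic $g'$ with
\[
g'(a)+dg\bigl(\sigma_\Gamma(a)\bigr)=0
\qquad\text{for all $\Gamma$ and all }a\in W\cap\Gamma_0,
\]
where $\sigma_\Gamma(a)$ is viewed in $T_aS$. For small real $\lambda$, let
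$C_-^\lambda\subset S_-$ be the curve $g+\lambda g'=0$, and let $Z_-^\lambda$ be
the corresponding block.

Consider the lines or conics near $\Gamma_0$ whose intersection points with
$S_-$ near $W$ lie on $C_-^\lambda$. Their proper transforms are admissible
curves in $Z_-^\lambda$. Since $H^1(\cN_{\Gamma/Z_-})=0$, they form a smooth
family over the $\lambda$-line, and the possible velocities at $\lambda=0$ are
$\sigma_\Gamma+\cJ_\Gamma$. On the positive side, the nearby lines in $Y$ and
the nearby exceptional fibres form smooth families with tangent spaces
$\cJ_\Gamma$.

For each vertex $v$ we seek a curve $\Gamma_v^\lambda$ in the family of
$\Gamma_v$, such that the ends agree along every edge. As
$\dim_\R\cJ_\Gamma=2|\partial\Gamma|$, there are as many unknowns as equations,
namely four for each edge. The linearisation at $\lambda=0$ is injective by
Lemma \ref{lem:linear}. So the implicit function theorem gives a solution
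depending smoothly on $\lambda$, with $\Gamma_v^0=\Gamma_v$.

Write the velocity of $\Gamma_v^\lambda$ at $\lambda=0$ as $u_v$ if $v$ is
positive and as $\sigma_{\Gamma_v}+u_v$ if $v$ is negative, with
$u_v\in\cJ_{\Gamma_v}$. For an edge $e=v_+v_-$ with label $p$, the common end
has velocity
\[
\xi_e+\eta_e:=u_{v_+}(p)=b_e+u_{v_-}(p)\in L_p\oplus L_p^\perp,
\qquad b_e:=b_{\Gamma_{v_-},p}.
\]
Hyperbolicity gives $\max|\eta_e|\le\eps\max|\xi_e|$ and
$\max|\xi_e-b_e|\le K\max|\eta_e|$. Hence
\begin{equation}\label{eq:size}
|\xi_e|\le2,\qquad|\xi_e+\eta_e-b_e|\le2\eps(K+1)\le c/2 .
\end{equation}
Together with \eqref{eq:offset}, this yields:

\begin{itemize}
\item[$(*)$] If two edges have the same label $p$, and their negative vertices
have different labels $\Gamma,\Gamma'$, then the difference of their velocities
is at distance more than $c$ from $T_pS\cap(T_p\Gamma+T_p\Gamma')$. In
particular it has norm more than $c$.
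\end{itemize}

\subsection{Disjointness}

Let $v\ne v'$ be vertices of the same sign. We show that $\Gamma_v^\lambda$ and
$\Gamma_{v'}^\lambda$ are disjoint for small $\lambda\ne0$.

Suppose first that $\Gamma_v\ne\Gamma_{v'}$. Positive curves are already
disjoint. Negative curves meet only at marked points, with distinct tangents, and
by $(*)$ they separate there to first order in $\lambda$.

If $\Gamma_v=\Gamma_{v'}$, it is enough to show that the relative velocity
$u:=u_v-u_{v'}$ has no zeros.

\medskip
\emph{Annuli and exceptional fibres.} Here we need only $u\ne0$. Suppose $u=0$.
Then corresponding edges at $v$ and $v'$ have equal velocities. Their other
vertices have equal labels: this is automatic if they are positive, and follows
from $(*)$ if they are negative. Unless that label is $P$, their fields are
equal too, since they agree at one end. Continuing, we get a label-preserving
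isomorphism from the chain of $v$ to that of $v'$ which sends $v$ to $v'$. By
Lemma \ref{lem:spaced}(i) it is the reversal of a single chain. But a reversal
exchanges either two adjacent vertices, which have opposite signs, or the two
edges at one vertex, which have different labels. This is a contradiction.

\medskip
\emph{Conics.} Take $p$ and $d$ from Lemma \ref{lem:spaced}(ii). The $d$-th
vertices of the two $p$-walks have different labels, so they are negative. By
$(*)$, the velocities of the edges entering them differ by more than $c$. Apply
\eqref{eq:mu} to the differences of the fields on the preceding annuli. This
gives
\begin{equation}\label{eq:lower}
\|u\|\ge|u(p)|\ge c\mu^{-d}.
\end{equation}

Now let $q\ne p$ and $k=\kappa d/2$. Put $m_0=|\xi_q(u)|$. For $1\le j\le k$,
put $m_j=|\xi(u_j)|$, where $u_j$ is the difference of the fields at the $j$-th
negative vertices of the two $q$-walks. By \eqref{eq:size}, $m_j\le4$.
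Hyperbolicity, applied to the differences, gives
\[
|\eta_q(u)|\le\eps\max(m_0,m_1),\qquad
m_j\le\tfrac14\max(m_{j-1},m_j,m_{j+1})\quad(1\le j<k).
\]
If $m_1>m_0$, the second inequality forces $m_{j+1}\ge4m_j$ for all $1\le j<k$,
and so $m_1\le4^{2-k}$. By \eqref{eq:kappa} and \eqref{eq:lower}, in either case
$m_1\le\|u\|$. Therefore $|\eta_q(u)|\le\eps\|u\|\le\rho\|u\|$ at both ends
$q\ne p$, and $u$ has no zeros by \eqref{eq:nozero}.

\medskip
There are finitely many pairs of vertices, so one small $\lambda\ne0$ separates
them all. Hyperbolicity is an open condition, so the curves $\Gamma_v^\lambda$
form a hyperbolic collection in $Z_+$ and $Z_-^\lambda$, with planes close to
the $L_p$. Relabelling each vertex $v$ by $\Gamma_v^\lambda$ does not change
$N_G$. This proves Proposition \ref{prop:sep}.\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $M$ be the manifold of Theorem \ref{thm:etcs}. For (i), apply Theorem
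\ref{thm:glue} to the collection and the pattern of Proposition \ref{prop:sep}.

For (ii), take $C_-$ from Proposition \ref{prop:ten}. By Corollary
\ref{cor:hyp}, Theorem \ref{thm:glue} applies to the ten curves. Fix $T\ge T_0$
and put $\phi=\phi_T$. Then every $N_G$ has a rigid associative immersion into
$(M,\phi)$, and by Proposition \ref{prop:top} these include all graph
manifolds.\qed

\begin{proof}[Proof of Corollary \ref{cor:count}]
Orient a connected trivalent graph with $2n$ vertices as in the proof of
Proposition \ref{prop:top}. Place a fork at each vertex and a single $\alpha$ on
each edge. The resulting pattern has $O(n)$ vertices, so the associative has
volume $O(n)$. The fibre of a fork is $\pm e_1$ at each of its free ends, and
$se_1=e_2$. So the fibres of adjacent forks do not match, and the forks are the
pieces of the JSJ decomposition. The homeomorphism type therefore determines the
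graph. For large $n$ there are more than $n^{n/2}$ isomorphism classes of
connected trivalent graphs with $2n$ vertices \cite{Bol}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ber} G.~Bera, \emph{Associative submanifolds in twisted connected sum
$G_2$-manifolds}, arXiv:2209.00156.

\bibitem{Bol} B.~Bollob\'as, \emph{The asymptotic number of unlabelled regular
graphs}, J. London Math. Soc. (2) \textbf{26} (1982), 201--206.

\bibitem{CLL} S.-K.~Chiu, Y.~Li and Y.-S.~Lin, \emph{From tropical curves to
special Lagrangians}, arXiv:2509.04843.

\bibitem{CHNP} A.~Corti, M.~Haskins, J.~Nordstr\"om and T.~Pacini,
\emph{$G_2$-manifolds and associative submanifolds via semi-Fano $3$-folds},
Duke Math. J. \textbf{164} (2015), 1971--2092.

\bibitem{DW} A.~Doan and T.~Walpuski, \emph{On counting associative submanifolds
and Seiberg--Witten monopoles}, arXiv:1712.08383.

\bibitem{DPW} S.~Dwivedi, D.~Platt and T.~Walpuski, \emph{Associative
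submanifolds in Joyce's generalised Kummer constructions}, Comm. Math. Phys.
\textbf{401} (2023), 2327--2353.

\bibitem{HL} R.~Harvey and H.~B.~Lawson, \emph{Calibrated geometries}, Acta Math.
\textbf{148} (1982), 47--157.

\bibitem{HHN} M.~Haskins, H.-J.~Hein and J.~Nordstr\"om, \emph{Asymptotically
cylindrical Calabi--Yau manifolds}, J. Differential Geom. \textbf{101} (2015),
213--265.

\bibitem{Joy1} D.~Joyce, \emph{Compact manifolds with special holonomy}, Oxford
University Press, 2000.

\bibitem{Joy2} D.~Joyce, \emph{Conjectures on counting associative $3$-folds in
$G_2$-manifolds}, arXiv:1610.09836.

\bibitem{Kov} A.~Kovalev, \emph{Twisted connected sums and special Riemannian
holonomy}, J. Reine Angew. Math. \textbf{565} (2003), 125--160.

\bibitem{Lan} T.~Langlais, \emph{Analysis and spectral theory of neck-stretching
problems}, arXiv:2301.03513.

\bibitem{MR} C.~Y.~Mak and H.~Ruddat, \emph{Tropically constructed Lagrangians in
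mirror quintic threefolds}, arXiv:1904.11780.

\bibitem{McL} R.~C.~McLean, \emph{Deformations of calibrated submanifolds}, Comm.
Anal. Geom. \textbf{6} (1998), 705--747.

\bibitem{MNS} G.~Menet, J.~Nordstr\"om and H.~N.~S\'a Earp, \emph{Construction of
$G_2$-instantons via twisted connected sums}, Math. Res. Lett. \textbf{28}
(2021), 471--509.

\bibitem{Mik} G.~Mikhalkin, \emph{Examples of tropical-to-Lagrangian
correspondence}, arXiv:1802.06473.

\bibitem{Nor} J.~Nordstr\"om, \emph{Extra-twisted connected sum
$G_2$-manifolds}, arXiv:1809.09083.

\bibitem{RS} C.~Robles and S.~Salur, \emph{Calibrated associative and Cayley
embeddings}, Asian J. Math. \textbf{13} (2009), 287--306.

\bibitem{SW} H.~N.~S\'a Earp and T.~Walpuski, \emph{$G_2$-instantons over twisted
connected sums}, Geom. Topol. \textbf{19} (2015), 1263--1285.

\bibitem{SD} B.~Saint-Donat, \emph{Projective models of K3 surfaces}, Amer. J.
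Math. \textbf{96} (1974), 602--639.

\bibitem{Wal} F.~Waldhausen, \emph{Eine Klasse von $3$-dimensionalen
Mannigfaltigkeiten I, II}, Invent. Math. \textbf{3} (1967), 308--333, and
\textbf{4} (1967), 87--117.

\end{thebibliography}

\end{document}
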